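\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\poly}{poly}
\renewcommand{\phi}{\varphi}

\title[A discrete Ax--Schanuel theorem]{A discrete Ax--Schanuel theorem for variations of Hodge structures}
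\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ax--Schanuel theorem of Bakker--Tsimerman constrains each atypical component of the intersection of an algebraic variety $V$ with the graph of a period map, but is vacuous for isolated points. We prove that all the atypical components in a ball of radius $R$, isolated points included, lie over a number of proper weak Mumford--Tate subvarieties which is polynomial in $R$ and $\deg V$. We also give a version for mixed variations, period matrices, and arithmetic families of varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History}

Ax \cite{Ax} showed that an algebraic variety can meet the graph of the exponential map in a component of excess dimension only above a coset of a proper subtorus. The analogue for Shimura varieties is due to Mok, Pila and Tsimerman \cite{MPT}, and Bakker and Tsimerman \cite{BT} proved it for every polarized integral variation of Hodge structures. Their theorem has since been extended to mixed variations \cite{Chiu,GK}, to flat principal bundles \cite{BCFN} and to period matrices \cite{BT2}. It has also been made uniform in families \cite{PS,BU}.

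These results say nothing about isolated intersections, because every point lies in a fiber of the period map and the fibers are weakly special. The uniform versions do not help: they produce finitely many \emph{families} of weakly special subvarieties, and the fibers form a single family. Yet an overdetermined system of equations in periods ought to have very few solutions, of whatever dimension. For exponential polynomials this expectation is Shapiro's conjecture, which is open (see \cite{DE}).

Here we bound the number of weakly special subvarieties needed to account for the entire intersection. The closest work we know of is that of Binyamini, Kiro, Kozma and Pila \cite{BKKP}, who combine point counting with an Ax--Schanuel theorem to show that tuples of Bessel zeros on a variety are sparse, and that of Binyamini, Hirata-Kohno, Kawashima and Salant \cite{BHKS}. The latter conjecture polynomial bounds for the unlikely intersections of a sharply o-minimal set with all varieties over $\Q$ of given degree and logarithmic height, and prove a weakened form for certain curves.

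\subsection{Statement of Results}

Let $\HH$ be a pure polarized integral variation of Hodge structures on a smooth connected quasi-projective complex variety $X$. After a finite \'etale cover, the monodromy group $\Gamma$ is neat and its Zariski closure $\G$ is connected; we assume this throughout. Let $D$ be the $\G(\R)^+$-orbit of a period point and $\check D$ its compact dual. Write $\phi:X\to\Gamma\backslash D$ for the period map, $\pi:D\to\Gamma\backslash D$ for the quotient, and
\[W=\{(x,z)\in X\times D\mid\phi(x)=\pi(z)\}.\]
For an irreducible subvariety $Z\subset X$, let $\G_Z$ be the connected algebraic monodromy group of its smooth locus. Let $D_Z\subset D$ be the associated weak Mumford--Tate domain, the $\G_Z(\R)^+$-orbit of a period point of $Z$. The irreducible components of $\phi^{-1}\pi(D_Z)$ are algebraic, and we call them \emph{weak Mumford--Tate subvarieties} attached to $D_Z$. One of them contains $Z$, and they are proper if $\dim D_Z<\dim D$.

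If $V\subset X\times\check D$ is algebraic, an irreducible component $U$ of $V\cap W$ is \emph{atypical} when $\dim V-\dim U<\dim D$. The main theorem of \cite{BT} states that such a $U$ projects into a proper weak Mumford--Tate subvariety.

Fix projective embeddings with which to measure degrees. Fix also an invariant metric on $D$, and let $B(R)$ be the ball of radius $R$ about a fixed base point.

\begin{thm}[Discrete Ax--Schanuel]\label{main}
There are constants $C,\kappa$, depending only on the data fixed above, with the following property. Let $V\subset X\times\check D$ be an algebraic subvariety of degree $d$, and let $R\geq1$. Then there are at most $C(dR)^\kappa$ weak Mumford--Tate subvarieties $X_i$, attached to domains $D_i$, such that every irreducible component $U$ of $V\cap W$ meeting $X\times B(R)$ projects into some $X_i$ with
\[\dim D_i\leq\dim V-\dim U.\]
In particular, the atypical components meeting $X\times B(R)$, including those of dimension zero, all project into a union of at most $C(dR)^\kappa$ proper weak Mumford--Tate subvarieties.
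\end{thm}

Nothing is assumed about the fields of definition of $X$ and $V$. Applying \cite{BT} in each fundamental domain would give a bound exponential in $R$, and typical intersections can indeed be exponentially numerous (\S\ref{sharp}).

The $X_i$ depend on $R$, so they might conceal many points. The next theorem shows that, away from a fixed closed subset of $V$, this happens only because of product decompositions. Let $\g_1,\dots,\g_s$ be the simple ideals of the $\Q$-Lie algebra of $\G$. Each is a subvariation of $\operatorname{End}\HH_\Q$, with its own period map $\phi_i$.

\begin{thm}\label{points}
Suppose that $V$ is irreducible, dominates $X$, and has $\dim V<\dim D$. There is a dense Zariski open $V^\circ\subset V$ such that, for every $R\geq1$, the set $V^\circ\cap W\cap(X\times B(R))$ projects into at most $C(dR)^\kappa$ irreducible subvarieties of $X$, on each of which some $\phi_i$ is constant. If $s=1$ and $\phi$ has finite fibers, its projection consists of at most $C(dR)^\kappa$ points.
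\end{thm}

Theorem \ref{main} concerns the translates $\gamma V$ with $\gamma\in\Gamma$, and it follows from a result on arbitrary algebraic families. For this we allow $\HH$ to be an admissible graded-polarized integral variation of mixed Hodge structures, with $D_Z$ defined as in \cite{GK}. Let $(\Omega,W,\delta)$ be one of the following.
\begin{itemize}
\item $\Omega=X\times\Fl$, where $\Fl$ is the flag variety containing the Hodge filtrations; $W$ is the graph of the multivalued period map; and $\delta(Z)=\dim D_Z$.
\item $\Omega=\PP$ is the algebraic frame bundle of $\HH\otimes\mathcal O_X$; $W$ is the flat leaf through an integral frame; and $\delta(Z)=\dim\G_Z$.
\end{itemize}
The second case governs the period integrals themselves, together with their derivatives. In \S\ref{fundamental} we choose an open set $\FF\subset W$ with $\Gamma\FF=W$. Say that $a\in\overline\Q{}^m$ has \emph{size at most $h$} if $[\Q(a):\Q]\leq h$ and each coordinate has absolute logarithmic height at most $h$.

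\begin{thm}\label{families}
For each $m$ there are constants $C,\kappa$ with the following property. Let $\VV\subset\Omega\times\C^m$ be a closed algebraic subvariety of degree $d$, with fibers $V_a\subset\Omega$, and let $h\geq1$. Then there are at most $C(dh)^\kappa$ irreducible subvarieties $Z_i\subset X$ such that, for every $a$ of size at most $h$, every irreducible component $U$ of $V_a\cap W$ meeting $\FF$ projects into some $Z_i$ with
\[\delta(Z_i)\leq\dim V_a-\dim U.\]
\end{thm}

For example, let $\HH$ be pure and $X$ affine, and take $V_a=\{x\}\times H$, where $H\subsetneq\check D$ is a hypersurface section of fixed degree. Consider the algebraic points $x$ of size at most $h$ whose period point in $\FF$ satisfies a nontrivial relation of that degree, with coefficients of size at most $h$. They all lie in $O(h^\kappa)$ proper weak Mumford--Tate subvarieties.

The bound in Theorem \ref{families} is optimal up to the value of $\kappa$, in both $d$ and $h$ (\S\ref{sharp}). In Theorem \ref{main}, the analogy with Shapiro's conjecture suggests a bound independent of $R$. We can neither prove nor disprove this.

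\subsection{Outline of the proof}

We gather the components, for all parameters $a$ of size at most $h$, into polynomially many analytic families, each with open image in an algebraic variety of parameters. The known Ax--Schanuel inequality is then applied to the total space of each family. This use of Ax--Schanuel goes back to Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}. Two estimates are needed to keep the number of families polynomial.

The first is a B\'ezout bound, polynomial in the degree, on the whole of $\FF$. Binyamini has obtained effective bounds in this setting \cite{BinLN}, and polynomial bounds on compact sets which depend on heights and on the distance to unlikely intersections \cite{BinFol}. We need a polynomial bound free of these quantities. We prove one by a topological degree argument in \S\ref{bezout}, and show in \S\ref{fundamental} that it applies up to the boundary of $X$.

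The second, in \S\ref{heights}, places the algebraic points of a set of positive codimension on a hypersurface of small degree. It adapts the proof of Wilkie's conjecture by Binyamini, Novikov and Zak \cite{BNZ}. The theorems are deduced in \S\ref{proof}.

\section{B\'ezout estimates}\label{bezout}

\subsection{Complexity}

A semialgebraic subset of $\R^N$ has \emph{complexity at most $d$} if it is a Boolean combination of sign conditions on at most $d$ real polynomials of degree at most $d$. Maps and $1$-forms are measured by their graphs. We write $\poly(d,\dots)$ for a quantity bounded by a polynomial in the listed arguments. The polynomial may depend on the fixed data and on the number of variables, which will always stay bounded. It never depends on the coefficients of the defining equations.

By a \emph{Nash manifold} we mean a semialgebraic real analytic submanifold of pure dimension. We use the following standard facts about sets of complexity at most $d$ \cite[Chapters 5, 11, 14]{BPR}.
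\begin{enumerate}
\item A set defined from them by a first-order formula of bounded length has complexity $\poly(d)$.
\item They admit an adapted cylindrical decomposition with $\poly(d)$ cells of complexity $\poly(d)$. If at each stage the polynomials are closed under differentiation in the last variable, every wall is the graph of a simple root of a polynomial of degree $\poly(d)$. Compact sets have triangulations with $\poly(d)$ simplices, compatible with given subsets.
\item Hence, by induction on dimension, they can be \emph{stratified} into $\poly(d)$ Nash manifolds of complexity $\poly(d)$ on which boundedly many given semialgebraic vector-valued $1$-forms have constant rank. Each stratum is open in the set of nonsingular zeros of a system of polynomials of degree $\poly(d)$.
\end{enumerate}

\subsection{Maps with nearly semialgebraic derivative}

\begin{prop}\label{valency}
There are constants $1>\delta_0>\delta_1>\dots>0$ with the following property. Let $S$ be a Nash manifold of dimension $e$, and let $\omega$ be a continuous semialgebraic $\R^e$-valued $1$-form on $S$ which is invertible on each tangent space. Suppose both have complexity at most $d$. If $F:S\to\R^e$ is a $C^1$ map with
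\[|dF(t)-\omega(t)|\leq\delta_e|\omega(t)|\qquad\text{for all }t\in TS,\]
then each fiber of $F$ has at most $\poly(d)$ points.
\end{prop}

For $e=2$, the number of preimages in a compact region is a winding number. The boundary splits into $\poly(d)$ arcs whose images have nearly constant direction, and this bounds the winding; compare \cite{KY}. The proof below does the same in higher dimension.

\begin{proof}
We induct on $e$. The case $e=0$ is clear, with $\delta_0=1/2$. Let $e\geq1$. Since $\delta_e$ will be less than $1$, the map $F$ is a local diffeomorphism.

\emph{Step 1: directions.} Choose disjoint finite ordered sets $E_{e-1},\dots,E_1$ of unit vectors in $\R^e$, and one more unit vector $v_*$. We require that any $e$ or fewer of all these vectors be independent, and that
\[\#E_i>(e-1)\,\#\mathbf B_{i+1},\qquad\text{where }\mathbf B_i=E_i\times\dots\times E_{e-1},\quad\mathbf B_e=\{\varnothing\}.\]
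We identify a tuple with its wedge product, and an $i$-plane with a unit $i$-vector up to sign. A hyperplane contains at most $e-1$ elements of $E_i$, so any $\#\mathbf B_{i+1}$ hyperplanes all miss some element. By compactness there is $c\in(0,1]$, depending only on $e$, such that for every $i$-plane $T$ with $1\leq i<e$, some $v\in E_i$ satisfies
\begin{equation}\label{label}
|T\wedge v\wedge b|\geq c\,|T\wedge b|\qquad\text{for all }b\in\mathbf B_{i+1}.
\end{equation}
Let $v(T)$ be the first such $v$. This is a fixed semialgebraic function of $T$. Put $\delta_e=c^e\delta_{e-1}/2$.

\emph{Step 2: a filtration.} Take finitely many points of a fiber $F^{-1}(y_0)$. For large $t$ they are interior to the compact set
\[Z_e=\{p\in S\mid |p|\leq t,\ \operatorname{dist}(p,\overline S\setminus S)\geq1/t\},\]
whose complexity is $\poly(d)$ independently of $t$. Choose successively closed semialgebraic sets $Z_e\supset Z_{e-1}\supset\dots\supset Z_0$ with $\dim Z_i\leq i$, such that for $i\geq1$ the difference $S_i=Z_i\setminus Z_{i-1}$ is empty or a Nash manifold of dimension $i$. Write $T_p=\omega(T_pS_i)$ for $p\in S_i$. For $1\leq i<e$ we also require that $v(T_p)$ be locally constant on $S_i$, and that $(S_{i+1},S_i)$ satisfy Whitney's condition (a). These are first-order conditions which fail only in dimension less than $i$ \cite[\S9.7]{BCR}, so the $Z_i$ can be taken of complexity $\poly(d)$. Triangulate $Z_e$ compatibly with them, using $\poly(d)$ simplices.

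\emph{Step 3: chains.} Consider integer combinations of symbols $\sigma\otimes b$, where $\sigma$ is an oriented simplex and $b$ is a possibly empty tuple of vectors. Define commuting differentials by
\[\partial'(\sigma\otimes b)=\partial\sigma\otimes b,\qquad\partial''(\sigma\otimes(b_1,\dots,b_j))=\sum_l(-1)^{l-1}\sigma\otimes(b_1,\dots,\widehat{b_l},\dots,b_j).\]
Let $\sigma$ have dimension $i$, with $1\leq i<e$. If its interior lies in $S_i$, let $v_\sigma$ be the value of $v(T_p)$ there; otherwise choose any $v_\sigma\in E_i$. Put $H(\sigma\otimes b)=\sigma\otimes(v_\sigma,b)$, so that $\partial''H+H\partial''=1$. Orient the $e$-simplices by $F$, and set
\[x_0=\sum_{\dim\sigma=e}\sigma\otimes\varnothing,\qquad x_j=H\partial'x_{j-1}\quad(1\leq j<e).\]
The absolute values of the coefficients of $x_j$ sum to $\poly(d)$. We have $\partial''x_0=0$, and by induction
\begin{equation}\label{zigzag}
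\partial''x_j=\partial'x_{j-1}-H\partial'\partial''x_{j-1}=\partial'x_{j-1}.
\end{equation}

We claim that $\partial'x_j$ is supported in $Z_{e-j-1}$. For $j=0$ this holds because $S_e$ is an oriented manifold. Let $j\geq1$ and $i=e-j$. By induction $\partial'x_{j-1}$ is a $\partial'$-cycle supported in $Z_i$. If an $(i-1)$-simplex has its interior in $S_i$, all the adjacent $i$-simplices of $Z_i$ carry the same vector $v_\sigma$. Its coefficient in $\partial'H\partial'x_{j-1}$ therefore vanishes, proving the claim.

In particular, if $\sigma\otimes b$ occurs in $x_j$, the interior of $\sigma$ lies in $S_{e-j}$. We claim that on this interior
\begin{equation}\label{margin}
|T_p\wedge b|\geq c^j.
\end{equation}
This is trivial for $j=0$. Otherwise $b=(v_\sigma,b')$, and $\sigma$ is a face of some $\tau$ with $\tau\otimes b'$ occurring in $x_{j-1}$. By condition (a) and the continuity of $\omega$, the plane $T_p$ lies in a limit $T'$ of planes $T_{p'}$ with $p'$ interior to $\tau$. Hence $|T_p\wedge b'|\geq|T'\wedge b'|\geq c^{j-1}$, and \eqref{label} gives \eqref{margin}.

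\emph{Step 4: degrees.} For an $i$-simplex $\sigma$ and a tuple $b$ of $j\leq e$ distinct vectors from Step 1, the map
\[\sigma\times[0,\infty)^j\to\R^e,\qquad(p,t)\mapsto F(p)-\textstyle\sum_lt_lb_l\]
is proper. Its image has measure zero if $i+j<e$. Choose $y$ near $y_0$ outside all these null sets. For $i+j=e$, let $\langle\sigma\otimes b\rangle$ be the degree of the map at $y$, and extend linearly. Then $\langle x_0\rangle$ is the number of preimages of $y$ in $Z_e$, which is at least the number of points chosen in Step 2.

For $i+j=e+1$ the boundary of $\sigma\times[0,\infty)^j$ has total degree zero. Thus $\langle\partial'z\rangle=\pm\langle\partial''z\rangle$ for chains $z$ of this bidegree, with a sign depending only on $i$. Let $z_j$ be obtained from $x_j$ by prefixing $v_*$ to every tuple. By \eqref{zigzag} we have $x_0=\partial''z_0$ and $x_j=\partial''z_j+\partial'z_{j-1}$. Therefore
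\[\langle x_0\rangle\leq\sum_{j=1}^{e-1}|\langle x_j\rangle|+|\langle\partial'z_{e-1}\rangle|.\]
The last term is $\poly(d)$, since it involves only vertices, for which the degree is $0$ or $\pm1$.

It remains to bound $\langle\sigma\otimes b\rangle$ for $\sigma\otimes b$ occurring in $x_j$, with $j\geq1$. Put $i=e-j$, and let $\lambda$ be the orthogonal projection onto $b^\perp\cong\R^i$. By \eqref{margin}, the interior of $\sigma$ lies in the Nash manifold
\[S_b=\{p\in S_i\mid|T_p\wedge b|>c^e/2\}.\]
On $S_b$ the singular values of $\lambda|_{T_p}$ are at most $1$ and their product exceeds $c^e/2$, so each exceeds $c^e/2$. Hence $|\lambda\,dF-\lambda\omega|\leq\delta_{e-1}|\lambda\omega|$ on $TS_b$. By induction $\lambda F$ takes the value $\lambda y$ at most $\poly(d)$ times on $S_b$. Each such point contributes at most $1$ to $|\langle\sigma\otimes b\rangle|$.
\end{proof}

\subsection{Leaves}

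\begin{defn}\label{leaf}
A \emph{leaf} is a set $L=\theta^{-1}(0)$, where $\theta:\NN\to\R^\ell$ is a real analytic map on a Nash manifold, for which there is a continuous semialgebraic $\R^\ell$-valued $1$-form $\omega$ with
\[|d\theta(t)-\omega(t)|\leq2^{-\ell}\delta_\ell|\omega(t)|\qquad\text{for all }t\in T\NN.\]
\end{defn}

We regard $(\NN,\theta,\omega)$ as fixed data. Note that $\ker d\theta=\ker\omega$, and that $L\times\R^n$ is again a leaf.

\begin{lemma}\label{cut}
Let $S\subset\NN$ have complexity at most $d$, and let $\lambda$ be a linear map on the ambient space. There are $\poly(d)$ Nash manifolds in $S$, of complexity $\poly(d)$, on which $(\theta,\lambda)$ is an immersion and whose union meets every connected component of every fiber of $(\theta,\lambda)|_S$.
\end{lemma}

\begin{proof}
We induct on $\dim S$. After stratifying, $S$ is a Nash manifold on which $K=\ker(\omega,d\lambda)|_{TS}$ has constant rank, and we may assume that the rank is positive. Put $g(p)=1/\operatorname{dist}(p,\overline S\setminus S)$, or $g=0$ if $S$ is closed. The function $\rho_u(p)=|p-u|^2+g(p)$ is proper, so it attains a minimum on each component of each fiber. These minima lie in the set $S_u$ of points at which either $g$ is not $C^1$ or $d\rho_u$ vanishes on $K$. If $g$ is $C^1$ near $p$, the $u$ with $p\in S_u$ form a proper affine subspace. Hence $\dim S_u<\dim S$ for some $u$, and we apply the inductive hypothesis to $S_u$.
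\end{proof}

\begin{thm}\label{components}
If $S\subset\NN$ has complexity at most $d$, then $S\cap L$ has at most $\poly(d)$ connected components.
\end{thm}

\begin{proof}
By Lemma \ref{cut} with $\lambda=0$, we may assume that $S$ is a Nash manifold of dimension $e\leq\ell$ and that $\omega$ is injective on its tangent spaces. By the Cauchy--Binet formula, $S$ is covered by the open sets on which a given coordinate projection $\mu:\R^\ell\to\R^e$, restricted to $\omega(T_pS)$, has determinant greater than $2^{-\ell}$ in absolute value. Proposition \ref{valency} applies to $\mu\theta$ and $\mu\omega$ on each of them.
\end{proof}

\section{Fundamental sets}\label{fundamental}

Let $\HH$ be pure or admissible mixed, of rank $r$. Its connection has regular singularities, and its local monodromy is unipotent because $\Gamma$ is neat. Let $W_\PP\subset\PP$ be the flat leaf through an integral frame.

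\begin{prop}\label{charts}
There are finitely many triples $(\QQ,L,\Phi)$, where $\QQ$ is a smooth closed subvariety of a complex affine space, $\Phi:\QQ\to\PP$ is a morphism, and $L$ is a leaf in the sense of Definition \ref{leaf}, such that:
\begin{enumerate}
\item $\NN$ is open in $\QQ$, the map $\theta$ is a holomorphic submersion, and $L$ is definable in $\R_{\mathrm{an,exp}}$;
\item $\ker\omega$ is spanned by regular vector fields on $\QQ$ which are everywhere independent;
\item $\Phi$ embeds $L$ as an open subset of $W_\PP$, and the projections of these subsets cover $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline X$ be a smooth projective compactification with simple normal crossing boundary. By compactness it is enough to work near a point $x_0\in\overline X$. Take an affine neighborhood $X'$ which trivializes the canonical extension \cite{Del} and has \'etale coordinates $q_1,\dots,q_n$ centered at $x_0$, with boundary $q_1\cdots q_k=0$. Flat frames are the solutions of $dp=Ap$. For $i\leq k$, let $A_i$ be the coefficient of $dq_i/q_i$ in $A$. The matrices $N_i=A_i(x_0)$ are nilpotent and commute, and we write $zN=\sum_{i\leq k}z_iN_i$. Near $x_0$ there is a holomorphic matrix $\Psi$ with $\Psi(x_0)=1$ such that $\Psi e^{(\log q)N}$ is flat. In particular
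\begin{equation}\label{residue}
A_i\Psi\equiv\Psi N_i\pmod{q_i},\qquad1\leq i\leq k.
\end{equation}

These congruences are a homogeneous linear system, with algebraic coefficients, in $\Psi$ and the quotients by the $q_i$. The analytic local ring is flat over the algebraic one, so $\Psi$ is a combination of algebraic solutions with holomorphic coefficients. Freezing the coefficients at $x_0$ gives a solution $\Psi_0$ of \eqref{residue} which is rational, regular at $x_0$, and equal to $1$ there.

The matrix $K=\Psi^{-1}\Psi_0$ commutes with $N_i$ along $q_i=0$. For $J\subset\{1,\dots,k\}$, let $K_J$ collect the terms of its Taylor series which involve, among $q_1,\dots,q_k$, exactly the $q_i$ with $i\in J$. Then $K_J$ commutes with $N_i$ for $i\notin J$, whence
\[\|e^{-zN}K_Je^{zN}\|\ll\prod_{i\in J}|q_i|(1+|z_i|)^{2r}.\]
Put $\Pi=\Psi e^{zN}$ and $\Pi_0=\Psi_0e^{zN}$. It follows that $\Pi^{-1}\Pi_0\to1$ as $x\to x_0$, uniformly in the region where $|z_i|^{4r}|q_i|<1$ for all $i\leq k$.

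Let $\QQ=(X'\cap X)\times\C^k\times\GL_r$, with coordinates $(x,z,p)$. Cover the part of $X$ in a small polydisk about $x_0$ by the $2^k$ sectors obtained by slitting each of the first $k$ disks along a real half-axis. Fix a sector and a branch of $\log q$ on it. Let $\NN\subset\QQ$ be the semialgebraic open set over this sector defined by
\[|z_i|^{4r}|q_i|<1\quad(i\leq k),\qquad\|\Pi_0^{-1}p-1\|<\varepsilon.\]
Set $\theta=(z-\log q,\ \Pi^{-1}p-1)$ and $\omega=(\omega_1,\omega_2)$, where
\[\omega_1=dz-dq/q,\qquad\omega_2=\Pi_0^{-1}(dp-Ap)-\omega_1N.\]
The form $\omega$ is semialgebraic, and $d\theta_1=\omega_1$. From $d\Pi=A\Pi+\Pi\,\omega_1N$ we obtain
\[d\theta_2-\omega_2=(\Pi^{-1}\Pi_0-1)(\omega_2+\omega_1N)-(\omega_1N)\theta_2.\]
Choose first $\varepsilon$ and then the polydisk small enough. Then the inequality of Definition \ref{leaf} holds, and $L$ is the whole graph $z=\log q$, $p=\Psi e^{(\log q)N}$ over the sector. This gives (1).

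For (2), lift the $\partial/\partial q_i$ to the distribution $dz=dq/q$, $dp=Ap$. For (3), put $\Phi(x,z,p)=(x,pg)$, with $g\in\GL_r(\C)$ chosen so that $\Phi(L)\subset W_\PP$.
\end{proof}

Let $\FF$ be the union of the sets $\Phi(L)$. Writing the Hodge filtration in a frame defines a morphism $\PP\to X\times\Fl$. It maps $W_\PP$ isomorphically to the graph of the period map, since $\Gamma$ acts freely. We keep the notation $\Phi$ and $\FF$ after composing with this morphism. In both settings $W=\Gamma\FF$.

The set $\FF$ is made of finitely many lifted sectors, as in \cite[\S3]{BT}, so the following estimate applies to it.

\begin{thm}[{\cite[Theorem 4.2]{BT}}]\label{smallheight}
Let $\HH$ be pure and $R\geq1$. If $\gamma\in\Gamma$ and $\gamma^{-1}\FF$ meets $X\times B(R)$, then the entries of the integer matrix $\gamma$ are bounded by $e^{O(R)}$.
\end{thm}

\section{Heights}\label{heights}

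Fix one of the leaves $L$ of Proposition \ref{charts}, viewed as a real manifold. A \emph{basic set} of complexity at most $d$ is a set $S\cap(L\times\R^n)$, where $S\subset\NN\times\R^n$ has complexity at most $d$. An \emph{$L$-set} of that complexity is its image under projection to some of the coordinates of $\R^n$. These sets are definable in $\R_{\mathrm{an,exp}}$, so they have the usual dimension theory. Stratifying by the rank of $\omega$ divides a basic set into $\poly(d)$ basic sets which are manifolds of pure dimension. The goal of this section is the following.

\begin{thm}\label{hypersurface}
Let $A\subset\R^m$ be an $L$-set of complexity at most $d$ with $\dim A<m$. The algebraic points of $A$ of size at most $h$ lie on an algebraic hypersurface of degree $\poly(d,h)$.
\end{thm}

The method is that of Bombieri--Pila \cite{BP}, with an auxiliary polynomial as in \cite{Wil}. As in \cite{BNZ}, derivatives are bounded by controlling their signs. As in \cite{Yom}, we parametrize only up to an exponentially small error.

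\subsection{Implicit functions}

The manifold $L\times\R^n$ has a frame $\xi_1,\dots,\xi_\mu$ of polynomial vector fields. Given polynomials $P_1,\dots,P_\mu$ of degree at most $d$ in $(x,y)\in\R^k\times(L\times\R^n)$, put $J=\det(\xi_iP_j)$ and
\[\Sigma(P)=\{(x,y)\mid P_1=\dots=P_\mu=0,\ J\neq0\}.\]
The projection $\Sigma(P)\to\R^k$ is a local analytic isomorphism. Its fibers have at most $\poly(d)$ points by Theorem \ref{components}.

\begin{lemma}\label{square}
An $L$-set $A\subset\R^{k+1}$ of complexity at most $d$ and dimension at most $k$ is covered by $\poly(d)$ sets which, up to permuting coordinates, have the form $\{(x,f(y))\mid(x,y)\in\Sigma(P)\}$. Here $f$ is a coordinate and $\deg P_i\leq\poly(d)$.
\end{lemma}

\begin{proof}
Write $A=\lambda(S\cap(L\times\R^n))$. By Lemma \ref{cut} and stratification, we may assume that $S$ is a stratum on which $\omega$ has constant rank and $(\theta,\lambda)$ is an immersion. Then $\lambda$ immerses the manifold $S\cap(L\times\R^n)$ into $A$, so its tangent spaces $\ker\omega|_{TS}$ have dimension at most $k$. At each point, some $k$ of the coordinates of $\lambda$ are therefore jointly injective on the tangent space. Call them $x$. The differentials of the equations of $S$ are then jointly injective on the tangent space to $L\times\R^{n-k}$ with $x$ fixed, and a subset of these equations has $J\neq0$.
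\end{proof}

Let $O\subset(0,1)^k$ be open, connected and semialgebraic. An \emph{implicit function} on $O$ is a function $f(x)=(Q/Q')(x,y(x))$, where $(x,y(x))$ is a continuous section of some $\Sigma(P)$, and $Q,Q'$ are polynomials with $Q'$ nowhere zero on the section. It has complexity at most $d$ if $O$ does and all these polynomials have degree at most $d$. By Cramer's rule and induction,
\begin{equation}\label{derivative}
\frac{\partial^jf}{\partial x_k^j}=\frac{Q_j}{(Q')^{j+1}J^{2j}}(x,y(x)),\qquad\deg Q_j=O((j+1)d).
\end{equation}

\subsection{Approximate parametrization}

Call a subset of $\R^k$ \emph{$(M,T)$-thin} if it lies within distance $e^{-M}$, in the sup norm, of the images of at most $T$ polynomial maps $[0,1]^{k-1}\to\R^k$ of degree and sup norm at most $T$. In $\R^0$ only the empty set is thin.

In the next lemma $M\geq1$, we abbreviate $\poly(d,s,M)$ to $\poly$, and \emph{thin} means $(M,\poly)$-thin. A union of $\poly$ thin sets is thin, as is the product of a thin set with $[0,1]$. Every thin set lies in a thin semialgebraic set of complexity $\poly$, namely the closed neighborhood in the definition.

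\begin{lemma}\label{thin}
The following hold for all $k\geq0$.
\begin{itemize}
\item[$(\mathrm A_k)$] An $L$-set in $[0,1]^k$ of complexity at most $d$ and dimension less than $k$ is $(M,\poly(d,M))$-thin.
\item[$(\mathrm B_k)$] Let $f_1,\dots,f_s$ be implicit functions of complexity at most $d$ on $O\subset(0,1)^k$, with $|f_i|\leq1$. Then $O$ is the union of a thin set and $\poly$ sets $Y$ with the following property. There are a map $u:Y\to[0,1]^k$ and polynomials $G_i$, of degree and sup norm $\poly$ on $[0,1]^k$, such that $|f_i-G_i\circ u|\leq e^{-M}$ on $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Both statements are trivial for $k=0$.

\emph{$(\mathrm A_k)$ and $(\mathrm B_{k-1})$ imply $(\mathrm B_k)$.} Put $\nu=\lceil2M+2\rceil$. Consider a derivative $\partial^jf_i/\partial x_k^j$, with $j\leq\nu+1$, which is not identically zero. In the notation of \eqref{derivative}, stratify $\Sigma(P)\cap\{Q_j=0\}$. The strata of dimension $k$ are open in $\Sigma(P)$, so they miss the section defining $f_i$ by analyticity. Applying $(\mathrm A_k)$ to the projections of the others shows that the zero set of the derivative is thin.

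Enclose all these zero sets in a thin semialgebraic set $E$, and take a cylindrical decomposition adapted to $O$ and $E$. The cells of $O$ which lie in $E$ or are not open form a thin set. Every other cell of $O$ has the form
\[\{(x',x_k)\mid x'\in O',\ \alpha(x')<x_k<\beta(x')\}.\]
On it write $x_k=\alpha+t(\beta-\alpha)$, and put $\varepsilon=e^{-M-1}$. The points with $t\notin[\varepsilon,1-\varepsilon]$ form a thin set, by $(\mathrm A_k)$ applied with $M+1$ to the graphs of $\alpha$ and $\beta$.

For fixed $x'$, view $f_i$ as a function $g$ of $t\in(0,1)$. For $1\leq j\leq\nu$ the derivative $g^{(j)}$ is monotone. If $0<\rho<\min(t,1-t)$, the mean value theorem for finite differences gives a point in each of $[t-\rho,t]$ and $[t,t+\rho]$ at which $|g^{(j)}|\leq(2j/\rho)^j$. By monotonicity the same bound holds at $t$, so
\[\frac{|g^{(j)}(t)|}{j!}\leq\left(\frac6{\min(t,1-t)}\right)^j.\]
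Cover $[\varepsilon,1-\varepsilon]$ by $O(M)$ intervals $[t_0,t_0+\eta]$, each at distance at least $12\eta$ from $\{0,1\}$. On such an interval, Taylor's formula gives
\[\Big|g(t_0+\eta v)-\sum_{j<\nu}c_{ij}(x')v^j\Big|\leq2^{-\nu}\quad(0\leq v\leq1),\qquad|c_{ij}|\leq1.\]

The $c_{ij}$ are implicit functions on $O'$ of complexity $\poly$. To see this, use \eqref{derivative} and adjoin $\alpha,\beta,x_k$ as unknowns. The new equations are the polynomials of which $\alpha$ and $\beta$ are simple roots, together with $x_k=\alpha+t_0(\beta-\alpha)$. The resulting Jacobian is block triangular and invertible.

Apply $(\mathrm B_{k-1})$ to the $c_{ij}$, with $M+\log(2\nu)$ in place of $M$. We obtain a thin subset of $O'$, maps $u'$ and polynomials $G_{ij}$. The points above the thin subset form a thin set. Elsewhere take $u=(u',v)$ and $G_i=\sum_jG_{ij}v^j$.

\emph{$(\mathrm A_k)$ and $(\mathrm B_k)$ imply $(\mathrm A_{k+1})$.} The $T$-tuples of maps allowed in the definition of thinness form a compact space. So it suffices to treat finite subsets of the given $L$-set, with a uniform $T$. By Lemma \ref{square}, we may assume that the finite set consists of points $(x,f(y))\in[0,1]^{k+1}$ with $(x,y)\in\Sigma=\Sigma(P)$.

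The set $\Sigma$ is closed in the Nash manifold $\{J\neq0\}\subset\R^k\times\NN\times\R^n$. On that manifold choose a proper continuous semialgebraic function $\rho\geq0$ of complexity $\poly(d)$, as in Lemma \ref{cut}. Choose $c$ large and $c'\in(1,2)$ so that the compact set
\[\Sigma_0=\Sigma\cap\{\rho\leq c,\ |f|\leq c'\}\]
contains our points, and so that the level sets $\rho=c$ and $|f|=c'$ have empty interior in $\Sigma$. By $(\mathrm A_k)$, the parts of their projections in $[0,1]^k$ lie in a thin semialgebraic set $E$.

Take a cylindrical decomposition adapted to $E$ and $[0,1]^k$. Our points above $E$, or above cells which are not open, form a thin set. Over any other cell $O$ of the cube, $\Sigma_0\to\R^k$ is a proper local homeomorphism, hence a trivial covering with $\poly(d)$ sheets. For each sheet apply $(\mathrm B_k)$, with $M+1$, to the functions $x_1,\dots,x_k,f/2$. The maps $(G_1,\dots,G_k,2G_{k+1})$ account for all remaining points outside a thin set.
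\end{proof}

\begin{proof}[Proof of Theorem \ref{hypersurface}]
Using the substitutions $x_i\mapsto\pm x_i^{\pm1}$, we may assume $A\subset[0,1]^m$. Let $\Delta$ be a large integer and put $\nu=\lfloor c\Delta^{1+1/m}\rfloor\geq\Delta$, where $c>0$ is a small constant. The constants implied by $O(\cdot)$ in this proof depend only on $m$.

Apply $(\mathrm A_m)$ with $M=\nu$. By Markov's inequality, the derivatives of order $j$ of the resulting polynomial maps are at most $T(2T^2)^j$. Subdivide their domains into cubes of side $1/\poly(T)$, rescale, and discard the cubes whose images are at distance more than $1$ from $[0,1]^m$. Then $A$ lies within $e^{-\nu}$ of the images of $\poly(d,\Delta)$ polynomial maps $\psi:[-\frac12,\frac12]^{m-1}\to\R^m$, each coordinate of which has coefficients of $\ell^1$-norm at most $4$.

Fix $\psi$. There are at least $2^{\Delta^{m+1}}$ polynomials $Q$ of degree less than $\Delta$ in each variable with integer coefficients in $[0,2^\Delta]$. For each of them, the coefficients of $Q\circ\psi$ have $\ell^1$-norm $e^{O(\Delta)}$. At most $\nu^{m-1}$ of these coefficients have order less than $\nu$, and there are $e^{O(\nu^m)}$ ways to specify those to within $2^{-\nu}$. If $c$ is small, two of the polynomials agree to this precision. Their difference $Q\neq0$ satisfies
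\[|Q(a)|\leq e^{O(\Delta)}2^{-\nu}\]
for all $a\in[0,1]^m$ within $e^{-\nu}$ of the image of $\psi$.

If $a$ has size at most $h$, Liouville's inequality gives either $Q(a)=0$ or $|Q(a)|\geq e^{-O(\Delta h^2)}$. Taking $\Delta$ to be a large multiple of $\lceil h\rceil^{2m}$ forces $Q(a)=0$. The product of the $Q$ over all $\psi$ defines the hypersurface.
\end{proof}

\section{The proofs of Theorems \ref{main}, \ref{points} and \ref{families}}\label{proof}

We use the known Ax--Schanuel theorems in the following form.

\begin{thm}\label{AS}
In either setting of Theorem \ref{families}, let $U$ be a connected locally closed complex submanifold of $W$, and let $Z$ be the Zariski closure of its projection to $X$. Then
\[\dim U^\Zar-\dim U\geq\delta(Z).\]
\end{thm}

For $X\times\Fl$ this is \cite[Theorem 1.1]{GK} and the description following it; see also \cite{Chiu}. In the pure case it is \cite[Theorem 1.1]{BT} applied over the smooth locus of $Z$. For $\PP$ it is \cite[Theorem 1.3]{BT2}, applied in the same way. One may first enlarge $U$ to a component of $U^\Zar\cap W$, since this does not increase the left side.

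\subsection{Gathering the components}

\begin{prop}\label{gather}
Let $\VV$ and $h$ be as in Theorem \ref{families}. There are $\poly(d,h)$ connected complex manifolds $\UU\subset\VV\cap(W\times\C^m)$ with the following property. Suppose that $a\in\R^m$ has size at most $h$, and that $U$ is an irreducible component of $V_a\cap W$ meeting $\FF$. Then some $\UU$ contains a nonempty open subset of $U\times\{a\}$ and satisfies
\begin{equation}\label{full}
\dim\UU\geq\dim U+\dim Y,
\end{equation}
where $Y$ is the Zariski closure of the projection of $\UU$ to $\C^m$.
\end{prop}

\begin{proof}
It is enough to treat the components meeting $\Phi(L)$, for one triple $(\QQ,L,\Phi)$. We prove the statement for parameters $a$ on a given irreducible variety $Y\subset\C^m$ of degree $\poly(d,h)$, by induction on $j=\dim Y$. The case $Y=\C^m$ is the proposition.

The constructible set
\[\{(p,a)\in\QQ\times Y\mid\Phi(p)\in V_a\}\]
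has complexity $\poly(d,h)$, and the distribution $\ker\omega$ is complex algebraic. Successively removing singular loci and loci where ranks drop, we divide this set into $\poly(d,h)$ smooth locally closed complex subvarieties $S$, of pure dimension and complexity $\poly(d,h)$, on which $\omega$ and $(\omega,da)$ have constant rank. Each $S_L=S\cap(L\times\C^m)$ is a complex manifold whose projection to $Y$ has constant rank. Identify $L$ with $\Phi(L)$. For each pair $(U,a)$ under consideration, some $S_L$ contains a nonempty connected open subset of $U\times\{a\}$.

Suppose the rank on $S_L$ is $j$, as it always is when $j=0$. We add the connected components of $S_L$ to the list. By Theorem \ref{components} there are $\poly(d,h)$ of them. Each has Zariski dense projection to $Y$, and it satisfies \eqref{full} whenever one of its fibers contains an open subset of $U$.

Suppose the rank is less than $j$. Choose a coordinate projection $\lambda:\C^m\to\C^j$ which is dominant on $Y$. The image of $S_L$ in $\C^j$ lies in a countable union of complex submanifolds of dimension less than $j$. Its intersection with $\R^j$ therefore has empty interior in $\R^j$, and it is an $L$-set of complexity $\poly(d,h)$. By Theorem \ref{hypersurface}, the parameters $a$ arising from $S_L$ lie on a hypersurface of degree $\poly(d,h)$ which does not contain $Y$. By B\'ezout's theorem, the components of its intersection with $Y$ have total degree $\poly(d,h)$. We apply the inductive hypothesis to each of them. The induction has depth at most $m$, so all bounds remain polynomial.
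\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
The real and imaginary parts of a point of size at most $h$ form a real point of size $O(h^2)$. Pulling $\VV$ back by $(a',a'')\mapsto a'+ia''$, we may therefore restrict to real $a$.

For each $\UU$ of Proposition \ref{gather}, let $Z$ be the Zariski closure of its projection to $X$. Suppose $\UU$ is associated to $(U,a)$. Since $U$ is irreducible, all of it projects into $Z$. The irreducible variety $\UU^\Zar$ dominates $Y$, and its fiber over $a$ is nonempty and contained in $V_a$. Hence $\dim\UU^\Zar\leq\dim Y+\dim V_a$.

Apply Theorem \ref{AS} to $\UU$ and the pullback of $\HH$ to $X\times\C^m$. Dominant morphisms preserve the connected algebraic monodromy group, so with \eqref{full} we obtain
\[\delta(Z)\leq\dim\UU^\Zar-\dim\UU\leq\dim V_a-\dim U.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\G$ is semisimple, hence closed in the space $\C^{r^2}$ of matrices. The family
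\begin{equation}\label{translates}
\VV=\{(w,g)\mid g\in\G(\C),\ w\in gV\}
\end{equation}
has degree $\poly(d)$. If $U$ meets $X\times B(R)$, then by Theorem \ref{smallheight} there is $\gamma\in\Gamma$ of size $O(R)$ such that $\gamma U$ meets $\FF$. Now $\gamma U$ is a component of $V_\gamma\cap W$ with the same projection to $X$ as $U$. Apply Theorem \ref{families} with $h=O(R)$. Take $D_i=D_{Z_i}$, and let $X_i$ be a weak Mumford--Tate subvariety attached to $D_i$ which contains $Z_i$.
\end{proof}

\subsection{A fixed exceptional set}

Let $V$ be as in Theorem \ref{points}. Let $V'\subset V$ be an irreducible subvariety, and let $Z$ be the closure of its projection to $X$. Call $V'$ \emph{large} if $\dim V'\geq\dim D_Z$ and no $\phi_i$ is constant on $Z$. The next lemma is a variant of the geometric Zilber--Pink theorem \cite{BKU,BU}, and its proof follows the same lines.

\begin{lemma}\label{large}
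The union of the large subvarieties is not Zariski dense in $V$.
\end{lemma}

\begin{proof}
We may replace $V$ by its smooth locus. Let $\PP_V$ be the pullback of $\PP$ to $V$, with its flag map $F:\PP_V\to\Fl$. There are finitely many conjugacy classes of connected semisimple subgroups of $\GL_r(\C)$. The orbits of all such subgroups in $\Fl$ therefore form a constructible family $(O_t)_{t\in T}$.

Divide $\{(p,t)\in\PP_V\times T\mid F(p)\in O_t\}$ into finitely many smooth irreducible locally closed subvarieties. On each, let $K$ be the distribution of tangent vectors which are horizontal for the flat connection and have $dt=0$. The connection and the differentials of the $\phi_i$ are algebraic. We can therefore arrange that $\dim O_t$, the rank of $K$, and the ranks of the $d\phi_i|_K$ are constant on each stratum. Then $K$ is integrable, and its integral manifolds immerse into $V$. Call a stratum \emph{bad} if $\operatorname{rank}K\geq\dim O_t$ and no $d\phi_i|_K$ is zero.

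Let $V'$ be large. The group $\G_Z$ is semisimple, and a local period image of $V'$ lies in a $\G_Z(\C)$-orbit $O_t$ of dimension $\dim D_Z$. A flat lift of a suitable small open subset of $V'$, paired with $t$, lies in one stratum and is tangent to $K$. That stratum is bad. So it suffices to show that no bad stratum dominates $V$.

Suppose one does. It then has a point above a Hodge generic point of $X$. Let $N\subset V$ be the image of a small integral manifold of $K$ through this point, and let $N'$ be its Zariski closure. The period image of $N$ lies in a translate of $O_t$, and $\dim N\geq\dim O_t$. Theorem \ref{AS}, applied over $V$ to the graph of the period map on $N$, gives
\[\dim D_{N'}\leq\dim V+\dim O_t-\dim N\leq\dim V<\dim D.\]
Thus $\G_{N'}\neq\G$. On the other hand, $N'$ has the same generic Mumford--Tate group as $X$, so $\G_{N'}$ is normal in $\G$ by \cite[Theorem 1]{And}. It therefore acts trivially on some $\g_i$. By the theorem of the fixed part \cite{Sch}, $\phi_i$ is constant on $N'$. This contradicts $d\phi_i|_K\neq0$.
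\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Let $V^\circ$ be the complement of the Zariski closure of the union of the large subvarieties. Apply Proposition \ref{gather} to the family \eqref{translates}, with $h=O(R)$.

Let $U$ be a component of $V\cap W$ through a point of $V^\circ\cap(X\times B(R))$. Choose $\gamma$ as in the proof of Theorem \ref{main}, and let $\UU$ be associated to $(\gamma U,\gamma)$. Let $V'\subset V$ be the Zariski closure of $\{g^{-1}w\mid(w,g)\in\UU\}$, and let $Z$ be the closure of its projection to $X$. Both are irreducible and depend only on $\UU$, and $U\subset V'$. The map $(w,g)\mapsto(g^{-1}w,g)$ embeds $\UU^\Zar$ in $V'\times Y$. By Theorem \ref{AS} and \eqref{full},
\[\dim D_Z\leq\dim V'+\dim Y-\dim\UU\leq\dim V'.\]
But $V'$ meets $V^\circ$, so it is not large. Hence some $\phi_i$ is constant on $Z$, and there are only $\poly(d,R)$ such $Z$.

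If $s=1$, the constancy of $\phi_1$ makes the adjoint monodromy of $Z$ finite. Then $\G_Z$ is trivial and $\phi$ is constant on $Z$, which gives the last assertion.
\end{proof}

\subsection{Sharpness}\label{sharp}

Suppose $\phi$ is not constant. Taking for $V$ a set of $d$ points of $W$ above distinct fibers of $\phi$ shows that the bounds must grow at least linearly in $d$. For the other two examples we use the $j$-function; passing to a neat level does not affect them.

First take the family $V_a=\{a\}$, with $a\in\C^2$. The points $(j(\sqrt{-n}),\sqrt{-n})$, for $n\geq1$, are algebraic of size $n^{O(1)}$ and have distinct first coordinates. They lie in finitely many translates of $\FF$. So the bound in Theorem \ref{families} must grow at least like a positive power of $h$.

Next let $V$ be the curve $x=z$, so that $\dim V=\dim D$. Choose $\tau_0$ with $j(\tau_0)=1$, and a small closed disk about $\tau_0$ whose translates under the modular group are disjoint. On this disk the modular transformations
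\[\gamma_n\tau=\frac{(n+1)\tau+1}{n\tau+1}\]
tend uniformly to $1$. By Rouch\'e's theorem, $j(\tau)=\gamma_n\tau$ has a solution $\tau_n$ in the disk for all large $n$. The points $z_n=\gamma_n\tau_n$ are distinct solutions of $j(z)=z$, and $z_n\in B(O(\log n))$. Thus typical intersections can lie over exponentially many points, and the hypothesis $\dim V<\dim D$ in Theorem \ref{points} cannot be relaxed to $\dim V\leq\dim D$.

\begin{thebibliography}{BHKS26}

\bibitem[And92]{And} Y.~Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. \emph{Compositio Math.} 82 (1992).

\bibitem[Ax71]{Ax} J.~Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93 (1971).

\bibitem[BCFN21]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo. A differential approach to Ax--Schanuel, I. arXiv:2102.03384.

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy. \emph{Real algebraic geometry}. Springer, 1998.

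\bibitem[BHKS26]{BHKS} G.~Binyamini, N.~Hirata-Kohno, M.~Kawashima, and Y.~Salant. Counting theorems for algebraic relations. arXiv:2604.15189.

\bibitem[Bin22]{BinFol} G.~Binyamini. Point counting for foliations over number fields. \emph{Forum Math. Pi} 10 (2022).

\bibitem[Bin24]{BinLN} G.~Binyamini. Log-Noetherian functions. arXiv:2405.16963.

\bibitem[BKKP26]{BKKP} G.~Binyamini, A.~Kiro, G.~Kozma, and J.~Pila. Counting Bessel zeros and applications. arXiv:2610.28477.

\bibitem[BKU24]{BKU} G.~Baldi, B.~Klingler, and E.~Ullmo. On the distribution of the Hodge locus. \emph{Invent. Math.} 235 (2024).

\bibitem[BNZ24]{BNZ} G.~Binyamini, D.~Novikov, and B.~Zak. Wilkie's conjecture for Pfaffian structures. \emph{Ann. of Math.} 199 (2024).

\bibitem[BP89]{BP} E.~Bombieri and J.~Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.} 59 (1989).

\bibitem[BPR06]{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in real algebraic geometry}. Second edition, Springer, 2006.

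\bibitem[BT19]{BT} B.~Bakker and J.~Tsimerman. The Ax--Schanuel conjecture for variations of Hodge structures. \emph{Invent. Math.} 217 (2019). arXiv:1712.05088.

\bibitem[BT22]{BT2} B.~Bakker and J.~Tsimerman. Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture. arXiv:2208.05182.

\bibitem[BU24]{BU} G.~Baldi and D.~Urbanik. Effective atypical intersections and applications to orbit closures. Preprint, 2024.

\bibitem[Chi21]{Chiu} K.~C.~T.~Chiu. Ax--Schanuel for variations of mixed Hodge structures. arXiv:2101.10968.

\bibitem[DE26]{DE} P.~D'Aquino and S.~Eterovi\'c. Revisiting the conjectures of Shapiro and Schanuel. arXiv:2611.11404.

\bibitem[Del70]{Del} P.~Deligne. \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}. Lecture Notes in Math. 163, Springer, 1970.

\bibitem[DR18]{DR} C.~Daw and J.~Ren. Applications of the hyperbolic Ax--Schanuel conjecture. \emph{Compositio Math.} 154 (2018).

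\bibitem[GK24]{GK} Z.~Gao and B.~Klingler. The Ax--Schanuel conjecture for variations of mixed Hodge structures. \emph{Math. Ann.} 388 (2024). arXiv:2101.10938.

\bibitem[HP16]{HP} P.~Habegger and J.~Pila. O-minimality and certain atypical intersections. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[KY96]{KY} A.~Khovanskii and S.~Yakovenko. Generalized Rolle theorem in $\R^n$ and $\C$. \emph{J. Dynam. Control Systems} 2 (1996).

\bibitem[MPT19]{MPT} N.~Mok, J.~Pila, and J.~Tsimerman. Ax--Schanuel for Shimura varieties. \emph{Ann. of Math.} 189 (2019).

\bibitem[PS21]{PS} J.~Pila and T.~Scanlon. Effective transcendental Zilber--Pink for variations of Hodge structures. arXiv:2105.05845.

\bibitem[Sch73]{Sch} W.~Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Invent. Math.} 22 (1973).

\bibitem[Wil15]{Wil} A.~J.~Wilkie. Rational points on definable sets. In \emph{O-minimality and Diophantine geometry}, Cambridge University Press, 2015.

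\bibitem[Yom08]{Yom} Y.~Yomdin. Analytic reparametrization of semi-algebraic sets. \emph{J. Complexity} 24 (2008).

\end{thebibliography}

\end{document}
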